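\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\gq}{{\mathfrak q}}
\newcommand{\gd}{{\mathfrak d}}
\newcommand{\gr}{{\mathfrak r}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{thm}{Theorem}
\newtheorem*{JOthm}{Theorem (James--Ono)}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Quadratic twists at Eisenstein primes]{Quadratic twists at Eisenstein primes and indivisibility of Hecke $L$-values}
\author{Claude}
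\date{Autonomous unpublished manuscript}

\begin{abstract}
A question which goes back to Kolyvagin asks whether an elliptic curve over $\Q$ has, for a given odd prime $p$, a quadratic twist with trivial $p$-Selmer group. We answer it affirmatively whenever the curve has a rational $p$-isogeny, with no condition on its reduction. We also show that every non-negative integer is a $p$-Selmer rank over $\Q$ when $p=3,5,7,13$. Both results follow from a general theorem on an arbitrary finite order character of an arbitrary totally real field: in a family of quadratic twists, the only obstructions to the $p$-indivisibility of a critical $L$-value at a negative integer are local. Unlike earlier results of this kind, the theorem does not require one indivisible value to be known in advance. We give further applications to even $K$-groups and to class groups in towers.
\end{abstract}

\maketitle

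\section{Introduction} \label{sec_intro}

Throughout, $p$ is an odd prime, and $F$ is a totally real field of degree $n$ with ring of integers $\cO$. We fix an embedding of $\overline{\Q}\subset\C$ into $\overline{\Q}_p$. For Fourier coefficients and $L$-values, the words ``integral'' and ``unit'' refer to this embedding, and $\equiv$ denotes congruence modulo the maximal ideal.

We begin with elliptic curves. Let $E$ be an elliptic curve over $\Q$, and let $E^d$ be its twist by a squarefree integer $d$. If the Selmer group $\Sel_p(E^d)$ vanishes, then $E^d$ has rank zero and its Tate--Shafarevich group has no element of order $p$. Is there always such a twist? This is the Selmer group form of a question of Kolyvagin (see \cite{OS,Pr}). The following result is proved in \cite{JO}, after the work of Ono and Skinner \cite{OS}.

\begin{JOthm}
If $p$ is sufficiently large in terms of $E$, then $\Sel_p(E^d)=0$ for infinitely many $d$.
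\end{JOthm}

The proof starts from one Fourier coefficient of a half-integral weight form which is not divisible by $p$, and produces infinitely many others. For a prescribed $p$, the difficulty is to find the first one.

We consider the Eisenstein primes of $E$, those for which $E$ has a rational $p$-isogeny. For $p=3$ there are positive proportion results \cite{BKLS}. If $E$ has a rational point of order $p$, then the descents of Mazur \cite{Ma79} and Frey \cite{Fr} reduce the question, under local hypotheses, to the indivisibility of class numbers of imaginary quadratic fields, and one can use the theorems of Wiles \cite{Wi15} and Beckwith \cite{Be}. Our first result covers every Eisenstein prime.

\begin{thm} \label{thm_ell} \mbox{}
\begin{itemize}
\item[\normalfont(i)] Let $E/\Q$ be an elliptic curve with a rational $p$-isogeny. Then $\Sel_p(E^d)=0$ for infinitely many $d$, and $\Sel_p(E^d)\simeq\Z/p\Z$ for infinitely many $d$.
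\item[\normalfont(ii)] Let $p\in\{3,5,7,13\}$ and $r\geq0$. There are infinitely many elliptic curves $E/\Q$ with $\Sel_p(E)\simeq(\Z/p\Z)^r$.
\end{itemize}
\end{thm}

The Selmer ranks in (ii) were known to be unbounded (see \cite{Fi,Mat}). We do not treat curves with irreducible $E[p]$, and we do not estimate the number of twists.

The character on the kernel of the isogeny need not be quadratic, so Theorem \ref{thm_ell} calls for an indivisibility theorem for arbitrary characters. Here the same difficulty appears. Kohnen and Ono \cite{KO} treated class numbers of imaginary quadratic fields for every $p>3$. Bruinier \cite{Br} treated the values $L(1-k,\chi)$ for quadratic $\chi$, with finitely many $p$ excluded for each $k$. Over totally real fields, the results of Takai, Beckwith and Ho\`ang on relative class numbers (see \cite{BH,Ho}) require in general that $p$ be large, or that a certain ``witness'' be computed and found prime to $p$. The constant term of an Eisenstein series is a natural witness, but it is itself an $L$-value, and it may be divisible by $p$.

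Our general result needs no witness. In order to state it, we identify finite order Hecke characters with characters of the absolute Galois group $G_F$, uniformizers corresponding to arithmetic Frobenius elements. Let $\omega$ be the mod $p$ cyclotomic character. For a finite set $\Sigma$ of finite places, $G_\Sigma$ is the Galois group of the maximal extension of $F$ unramified outside $\Sigma$ and infinity, and $L_\Sigma$ is an $L$-function with the Euler factors at $\Sigma$ removed.

Let $S$ be a finite set of finite places, and let $\delta=(\delta_v)\in\prod_{v\in S}F_v^\times$. We denote by $\cK=\cK(S,\delta)$ the set of totally real quadratic extensions $K=F(\sqrt\xi)$ such that $\xi\in\delta_vF_v^{\times2}$ for all $v\in S$. Let $\chi_K$ and $\chi_{\delta_v}$ be the characters of $K/F$ and of $F_v(\sqrt{\delta_v})/F_v$. Let $S_K$ consist of $S$ and the finite places which ramify in $K$.

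\begin{thm} \label{thm_general}
Let $\rho:G_F\to\overline{\F}_p^\times$ be a totally even character. Let $S$ contain the places above $p$ and those where $\rho$ ramifies, and assume that
\begin{equation} \label{eq_local}
\rho\chi_{\delta_v}\neq\omega \quad\text{on } G_{F_v}\text{ for every } v\in S.
\end{equation}
Then there are infinitely many $K\in\cK(S,\delta)$ such that
\begin{equation} \label{eq_acyclic}
H^i(G_{S_K},\rho\chi_K)=0\quad\text{for all } i.
\end{equation}
For these $K$, the value $L_S(1-k,\psi\chi_K)$ is a unit whenever $k\geq2$ and $\psi$ is a finite order Hecke character, unramified at the finite places outside $S$, whose reduction satisfies $\omega^k\overline\psi=\rho$.
\end{thm}

Condition \eqref{eq_local} is also necessary. If it fails at $v$, then $H^2(F_v,\rho\chi_K)$ is a non-zero quotient of $H^2(G_{S_K},\rho\chi_K)$ for every $K\in\cK$. The condition excludes at most one square class at each place, so a suitable $\delta$ exists for every $\rho$.

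In particular, for every $k\geq2$ and every odd $p$, regular or not, the number $B_{k,\chi}/k$ is a $p$-adic unit for infinitely many quadratic Dirichlet characters $\chi$. We record two more consequences.

\begin{thm} \label{thm_app} \mbox{}
\begin{itemize}
\item[\normalfont(i)] Let $m\geq1$. There are infinitely many totally real, and infinitely many totally imaginary, quadratic extensions $K/F$ such that
\[
\mathsf K_{2m}(\cO_K)\otimes\Z_p\simeq\mathsf K_{2m}(\cO)\otimes\Z_p .
\]
\item[\normalfont(ii)] Let $\alpha:G_F\to\overline{\F}_p^\times$ be totally odd. There is an infinite tower $F=F_0\subset F_1\subset\cdots$ of totally real quadratic extensions in which the dimension of the space $H^1_{\mathrm{ur}}(F_j,\alpha)$ of everywhere unramified classes is constant.
\end{itemize}
\end{thm}

The dimension in (ii) is the rank of the $\alpha$-component of the class group of the extension of $F_j$ cut out by $\alpha$. Washington's theorem \cite{Wa} provides towers in which this rank is bounded when the field cut out by $\alpha$ is abelian over $\Q$. Its use is the source of the abelian hypothesis in the work of Skinner and Wiles \cite{SW}.

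The idea of the proof of Theorem \ref{thm_general} is as follows. If no $L$-value in the family is a unit, we twist by a character of order $p$, ramified at auxiliary primes, and divide the resulting Eisenstein series by the common factor of its coefficients. Modulo $p$, the quotient obeys a Sturm bound which does not depend on the auxiliary primes. By Chebotarev's theorem, these primes can be chosen so that the bound is violated.

The auxiliary primes are those of Kolyvagin's theory of derived Stickelberger elements \cite{Ko}. Their removal from the level is a variant of a lemma of Mazur \cite[Lemma II.5.9]{Ma77}. The use of the operators $U$ and $V$ together with Sturm's theorem \cite{St} comes from \cite{KO}.

We construct the Eisenstein series in Section \ref{sec_eis}. The theorems are proved in Section \ref{sec_proofs}. The main outside inputs, both stated there, are the $q$-expansion principle and a formula for the valuation of an $L$-value which comes from the Iwasawa main conjecture.

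\section{The Eisenstein series $\cE_Q$} \label{sec_eis}

In this section, $\psi$ is a totally even Hecke character of finite order prime to $p$. We make the following assumptions.
\begin{itemize}
\item[(A1)] $S$ contains the primes which divide $2p$, the different $\gd$ of $F$, or the conductor of $\psi$.
\item[(A2)] The ring $\cO_S$ of $S$-integers has class number one.
\item[(A3)] Some $\delta_v$ is not a square, and every $K\in\cK$ ramifies outside $S$.
\end{itemize}

The valuations of the $S$-units form a subgroup of finite index in $\Z^S$. By (A2), we can therefore fix $c$ so large that every $K\in\cK$ is $F(\sqrt{\xi_K})$, where $\ord_v\xi_K\in\{0,1\}$ for $v\notin S$, and
\[
\xi_K\in\Omega_v:=\{x\in\delta_vF_v^{\times2}: |\ord_vx|\leq c\}\quad\text{for } v\in S.
\]
Let $\Xi$ be the set of totally positive $\xi\in\cO_S$ which lie in $\Omega_v$ for all $v\in S$. For $\xi\in\Xi$ we have $F(\sqrt\xi)\in\cK$, and we put $\|\xi\|=\prod_{v\notin S}Nv^{\ord_v\xi}$.

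We call a prime $\gq\notin S$ \emph{admissible} if it is principal, $\psi(\gq)=1$, $N\gq\equiv1\pmod p$, and every $S$-unit is a $p$-th power modulo $\gq$. By (A2), the ray class group of $\cO_S$ modulo $\gq$ is $(\cO/\gq)^\times/\cO_S^\times$. Hence there is a Hecke character $\nu_\gq$ of order $p$ and conductor $\gq$ which is trivial on $F_v^\times$ for $v\in S$ and $v\mid\infty$. For a finite set $Q$ of admissible primes, put
\[
\eta=\eta_Q=\psi\prod_{\gq\in Q}\nu_\gq .
\]

We write $q^\xi=\exp(2\pi i\sum_j\xi^{(j)}z_j)$, where the $\xi^{(j)}$ are the conjugates of $\xi$. Let $\Gamma(\gm)\subset\SL_2(\cO)$ be the principal congruence subgroup of level $\gm$. For a non-zero $t\in\cO$, put $\theta_t=\sum_{y\in t\cO}q^{y^2}$ and
\[
\Gamma(\gm,t)=\left\{\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma(\gm): a\equiv d\equiv1 \bmod t,\ \ c\equiv0\bmod t^2\right\}.
\]

\begin{prop} \label{prop_eis}
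There is an ideal $\gm$, divisible only by primes in $S$, with $\Xi\subset\Lambda:=(\gm\gd)^{-1}$, such that for every finite set $Q$ of admissible primes there is a series $\cE_Q=\sum_{\xi\in\Xi}a(\xi)q^\xi$ with the following properties.
\begin{itemize}
\item[\normalfont(i)] Let $t\cO$ be squarefree, prime to $S$, and divisible by all $\gq\in Q$. Then $\cE_Q\theta_t$ is a Hilbert modular form of parallel weight $3$ on $\Gamma(\gm,t)$.
\item[\normalfont(ii)] For $\xi\in\Xi$ and $K=F(\sqrt\xi)$ we have
\[
a(\xi)=u_K\,\|\xi\|^{3/2}\,L_S(-1,\eta\chi_K)\prod_{v\notin S}P_v(\xi),
\]
where $u_K$ is an algebraic number which is a unit and depends only on $K$ and $Q$.
\item[\normalfont(iii)] For $v\notin S\cup Q$, with $x=\eta(v)^{-1}Nv^{-2}$ and $j=\lfloor\ord_v\xi/2\rfloor$, we have
\[
P_v(\xi)=\sum_{0\leq i\leq j}(Nv\,x^2)^i-\chi_K(v)\,x\sum_{0\leq i<j}(Nv\,x^2)^i .
\]
For $v\in Q$, the number $P_v(\xi)$ is algebraic and integral, and
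\begin{equation} \label{eq_projector}
P_v(\xi)\equiv\begin{cases}2&\text{if }\xi\in F_v^{\times2},\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{itemize}
\end{prop}

Outside $Q$, the calculation is that of Shimura \cite{Sh}. The important point is the choice of the section at $Q$, which yields \eqref{eq_projector}.

\begin{proof}
Let $\A$ be the adeles of $F$, and let $e=\prod e_v$ be the character of $\A/F$ with $e_v(u)=\exp(2\pi iu)$ at the real places. Put $\mathbf n(u)=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ and $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and let $\mathbf B\subset\SL_2$ be the upper triangular subgroup. Let $\mathbf r$ be the Weil representation of the metaplectic double cover of $\SL_2(\A)$ on the Schwartz space of $\A$. Thus $\mathbf r(\mathbf n(u))\phi(y)=e(uy^2)\phi(y)$, and $\mathbf r(w)$ is a Fourier transform.

Let $\phi=\prod\phi_v$ be a Schwartz function, and let $f=\prod f_v$ be a smooth function on $\SL_2(\A)$ such that
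\[
f\left(\left(\begin{smallmatrix}a&b\\0&a^{-1}\end{smallmatrix}\right)g\right)=\eta(a)^{-1}|a|^2f(g).
\]
The Eisenstein series
\begin{equation} \label{eq_adelic}
\sum_{\gamma\in\mathbf B(F)\backslash\SL_2(F)}f(\gamma g)\,(\mathbf r(\gamma g)\phi)(0)
\end{equation}
converges absolutely, since $2+\frac12>2$. For finite $v$, give $\cO_v$ volume one and put
\[
A_v(u)=f_v(w\mathbf n(u))\int e_v(uy^2)\phi_v(y)\,dy,\qquad
\widehat A_v(\xi)=\int A_v(u)e_v(-\xi u)\,du .
\]

We now choose the local data, writing $(c,d)$ for the bottom row of $g$.

At a real place, let $f_v(g)=(ci+d)^{-2}$ and $\phi_v(y)=\exp(-2\pi y^2)$.

At $v\in S$, let $f_v$ vanish on $\mathbf B(F_v)$, and let $u\mapsto f_v(w\mathbf n(u))$ be the Schwartz function whose Fourier transform is $|\xi|_v^{3/2}\mathbf 1_{\Omega_v}(\xi)$. Let $\phi_v$ have integral one and be supported sufficiently near $0$. Then $\widehat A_v(\xi)=|\xi|_v^{3/2}\mathbf 1_{\Omega_v}(\xi)$. Since $\eta_v=\psi_v$, these data do not depend on $Q$.

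At a finite $v\notin S$, let $\phi_v=\mathbf 1_{\cO_v}$. For $g\in\SL_2(\cO_v)$, let $f_v(g)=\eta_v(c)$ if $c\in\cO_v^\times$, and $f_v(g)=\eta_v(d)$ otherwise. If $v\notin Q$, this is the spherical vector. Whether or not $v\in Q$, the Iwasawa decomposition gives
\[
f_v(w\mathbf n(u))=\begin{cases}1&\text{if }u\in\cO_v,\\ \eta_v(u)|u|_v^{-2}&\text{otherwise.}\end{cases}
\]

The identity coset in \eqref{eq_adelic} contributes nothing when $g$ has trivial finite part. The corresponding classical form of weight $5/2$ is therefore a non-zero constant times
\[
\sum_{u\in F}\ \prod_{v\nmid\infty}A_v(u)\prod_{j=1}^n(z_j+u^{(j)})^{-5/2}.
\]
By Poisson summation and the product formula, this is a non-zero constant times
\begin{equation} \label{eq_expansion}
\sum_{\xi}\|\xi\|^{3/2}\prod_{v\notin S}\widehat A_v(\xi)\,q^\xi ,
\end{equation}
where $\xi$ is totally positive and lies in $\Omega_v$ for $v\in S$. For $v\notin S$, the function $A_v$ is $\cO_v$-periodic, so only $\xi\in\Xi$ occur. We will take $\cE_Q$ to be a constant multiple of \eqref{eq_expansion}.

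In order to prove (i), multiply \eqref{eq_adelic} by the theta function whose finite Schwartz data are $\mathbf 1_{t\cO_v}$. The product is an automorphic form on $\SL_2(\A)$ itself, holomorphic of weight $3$. At $v\in S$, it is fixed by an open subgroup independent of $Q$ and $t$. This determines $\gm$, which we shrink so that $\Xi\subset\Lambda$. At $v\notin S$ with $v\nmid t$, the product is fixed by $\SL_2(\cO_v)$. At $v\mid t$, the congruences defining $\Gamma(\gm,t)$ give a subgroup of $\SL_2(\cO_v)$ which fixes $f_v$. This subgroup has odd pro-order, so it lifts uniquely to the double cover, and the lift fixes both $\mathbf 1_{\cO_v}$ and $\mathbf 1_{t\cO_v}$. This proves (i).

We next calculate $\widehat A_v$ for $v\notin S$. Let $\varpi$ be a uniformizer, $N=Nv$, and $x=\eta_v(\varpi)^{-1}N^{-2}$. Write $\xi=\varpi^m\xi'$ with $\xi'\in\cO_v^\times$. Let $\mathfrak g=\sum_{a\bmod v}(\frac av)e_v(a/\varpi)$, so that $\mathfrak g^2=(\frac{-1}v)N$. For $\varepsilon\in\cO_v^\times$ and $h\geq1$, we have
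\[
\int_{\cO_v}e_v(\varepsilon\varpi^{-h}y^2)\,dy=
\begin{cases}N^{-h/2}&\text{for even }h,\\ N^{-(h+1)/2}\left(\frac\varepsilon v\right)\mathfrak g&\text{for odd }h.\end{cases}
\]
Write $\widehat A_v(\xi)=1+\sum_{h\geq1}I_h$, where $I_h$ is the integral over $\ord_vu=-h$.

If $v\notin Q$, the non-zero terms are
\[
I_h=\begin{cases}
x^hN^{h/2}(1-N^{-1})&\text{for even }h\leq m,\\
-x^hN^{h/2-1}&\text{for even }h=m+1,\\
x^hN^{(h-1)/2}\left(\frac{\xi'}v\right)&\text{for odd }h=m+1.
\end{cases}
\]
Adding them, we find that $\widehat A_v(\xi)=(1-x^2)(1-\chi_K(v)x)^{-1}P_v(\xi)$, with $P_v$ as in (iii).

If $v\in Q$, then $\eta_v$ has order $p$ on $\cO_v^\times$, so only $h=m+1$ contributes. Here $x\equiv N\equiv1$ and $\eta_v(\varepsilon)\equiv1$. For odd $m$, we obtain
\[
I_h=x^hN^{h/2-1}\sum_{\varepsilon\in(\cO/v)^\times}\eta_v(\varepsilon)e_v(-\xi'\varepsilon/\varpi)\equiv-1,
\]
and for even $m$,
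\[
I_h=x^hN^{(h-3)/2}\mathfrak g\sum_{\varepsilon\in(\cO/v)^\times}\eta_v(\varepsilon)\left(\frac\varepsilon v\right)e_v(-\xi'\varepsilon/\varpi)
\equiv\left(\frac{-\xi'}v\right)\mathfrak g^2\equiv\left(\frac{\xi'}v\right).
\]
Thus $P_v:=\widehat A_v$ satisfies \eqref{eq_projector}.

Since $\eta\chi_K$ ramifies at every $v\in Q$, we conclude that
\[
\prod_{v\notin S}\widehat A_v(\xi)=\frac{L_S(2,\eta^{-1}\chi_K)}{L_S(4,\eta^{-2})}\prod_{v\notin S}P_v(\xi).
\]
The functional equation converts $L_S(2,\eta^{-1}\chi_K)$ into $L_S(-1,\eta\chi_K)$. The local factors which it introduces at $S$ and at infinity are finite, non-zero and independent of $K$. The others are products of roots of unity, tame Gauss sums and powers of $\sqrt{Nv}$ with $v\nmid p$, hence are units. Dividing \eqref{eq_expansion} by the factors independent of $K$, we obtain (ii).
\end{proof}

\section{Proofs of the Theorems} \label{sec_proofs}

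We keep the notation and assumptions of Section \ref{sec_eis}, and begin with a Sturm bound which does not depend on $Q$.

Fix positive real numbers $\tau_j$ such that the map $\tau(\xi)=\sum_j\tau_j\xi^{(j)}$ from $F$ to $\R$ is injective. A lattice in $F$ has only finitely many totally positive elements with bounded $\tau$. The \emph{leading exponent} of a series $\sum b(\xi)q^\xi\not\equiv0$ with integral coefficients is the $\xi$ with $b(\xi)\not\equiv0$ for which $\tau(\xi)$ is least. Leading exponents add under multiplication. For series with exponents in $\Lambda$, we put
\[
\Big(\sum b(\xi)q^\xi\Big)\Big|U_{t^2}=\sum_{\xi\in\Lambda}b(t^2\xi)q^\xi,\qquad
\Big(\sum b(\xi)q^\xi\Big)\Big|V_{t^2}=\sum_{\xi\in\Lambda}b(\xi)q^{t^2\xi}.
\]

We use the $q$-expansion principle of Deligne and Ribet \cite[\S\S4--5]{DR} in the following form.

\begin{itemize}
\item[(QE)] Let $t$ be prime to $p$, and let $H$ be a form of parallel integral weight on $\Gamma(\gm t)$ with algebraic coefficients. Then these coefficients lie in a number field. If they are integral, then so are those of $H|\gamma$ for every $\gamma\in\Gamma(\gm)$.
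\end{itemize}

(One may take $\gamma\equiv1$ modulo a high power of $p$. The expansion of $H|\gamma$ is then the value of $H$ on a Tate object with its canonical level structure at $p$, and this object is defined over a $p$-integral base.) In particular, $\Gamma(\gm)$ preserves congruences between such forms.

\begin{prop} \label{prop_sturm}
There is a constant $B$ with the following property. Let $t\cO$ be squarefree and prime to $S$. Let $\Phi=\sum b(\xi)q^\xi$ be a form of weight $3$ on $\Gamma(\gm,t)$ whose coefficients are algebraic and integral. Assume that $b(\xi)\equiv0$ whenever $\ord_v\xi=1$ for some $v\mid t$. If $\Phi|U_{t^2}\not\equiv0$, then its leading exponent $\xi$ satisfies $\tau(\xi)\leq B$.
\end{prop}

\begin{proof}
We first show that there is a constant $C$ such that $\tau(\xi)\leq Ck$ whenever $\xi$ is the leading exponent of a form $f$ of weight $k\geq1$ on $\Gamma(\gm)$. We count leading exponents, in the manner of Okounkov \cite{Ok}.

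Put $a_0=0$, and choose $a_1,\dots,a_n\in\cO$ whose squares are linearly independent over $\Q$. For a large integer $M$, the series
\[
g_i=\Big(\sum_{y\in a_i+M\cO}q^{y^2}\Big)^2\qquad(0\leq i\leq n)
\]
have leading exponents $2a_i^2$. They are forms of weight $1$ on some congruence subgroup $\Gamma'\subset\Gamma(\gm)$. Write $\xi=\sum_{i\geq1}2c_ia_i^2$ with $c_i\in\Q$. Let $D$ be a common denominator of the $c_i$, and let $\mu=\max|c_i|$. We may assume that $\mu>0$.

For a large weight $\kappa$, let $J$ be the least multiple of $D$ with $J\mu>\kappa/2n$. Then $J\mu\leq\kappa/n$. Consider the monomials $f^jg_0^{m_0}\cdots g_n^{m_n}$ of weight $\kappa$ with
\[
J\mid j,\qquad 0\leq j\leq\kappa/2k,\qquad 0\leq m_1,\dots,m_n\leq\kappa/2n .
\]
Their leading exponents are distinct, so they are linearly independent. Their number is at least $(n\mu/2k)(\kappa/2n)^n$. Since $\dim M_\kappa(\Gamma')=O(\kappa^n)$, the ratio $\mu/k$ is bounded independently of $f$. This gives $C$.

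Now let
\[
\Gamma_1=\left\{\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma(\gm): a\equiv d\equiv1,\ b\equiv0\bmod t\right\}.
\]
The function $\Phi(z/t^2)$ is modular on the subgroup of $\Gamma_1$ where $t^2$ divides the upper right entry. The cosets of this subgroup are represented by $\mathbf n(u)$ with $u\in t\gm/t^2\gm$. Averaging over them, we see that
\[
H=\sum_{\xi\in t\Lambda}b(\xi)q^{\xi/t^2}
\]
is a form of weight $3$ on $\Gamma_1$. Our assumption on $\Phi$ implies that $H\equiv\Phi|U_{t^2}$.

The group $\Delta=\Gamma(\gm)/\Gamma(\gm t)=\SL_2(\cO/t)$ is generated by its upper and lower unipotent elements. The lower ones fix $H$. The upper ones fix its reduction, whose exponents lie in $\Lambda$. By (QE), we have $H|\gamma\equiv H$ for all $\gamma\in\Delta$. Thus $\prod_{\gamma\in\Delta}H|\gamma$ is a form of weight $3|\Delta|$ on $\Gamma(\gm)$ which is congruent to $H^{|\Delta|}$. The proposition follows with $B=3C$.
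\end{proof}

We turn to the $L$-values, for which we use the following form of Lichtenbaum's formula.

\begin{itemize}
\item[(MC)] Let $k\geq2$. Let $\varphi$ be a finite order character of $G_F$ with values in the ring of integers $R$ of a finite extension of $\Q_p$, such that $\omega^k\overline\varphi$ is totally even and non-trivial. Let $\Sigma$ contain the places above $p$ and the finite places where $\varphi$ ramifies. Then the length of the $R$-module $H^2(G_\Sigma,R(k)\otimes\varphi)$ equals the normalized valuation of $L_\Sigma(1-k,\varphi)$.
\end{itemize}

For $\varphi$ of order prime to $p$, this follows from the main conjecture proved by Wiles \cite{Wi90}. In general, it is the specialization at $\varphi$ of the case of the equivariant Tamagawa number conjecture proved by Johnston and Nickel \cite[Theorem 1.3]{JN}, who make no assumption on $\mu$-invariants.

Put $\rho=\omega^2\overline\psi$, with values in a finite field $\F$, and assume \eqref{eq_local}. Let $R=W(\F)[\zeta_p]$, with uniformizer $\lambda=\zeta_p-1$. For $K\in\cK$, write $\rho_K=\rho\chi_K$ and $\rho_K^*=\omega\rho_K^{-1}$. By (A3), both characters ramify outside $S$. Define
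\[
X_K=H^1(G_{S_K},\rho_K),\qquad
Y_K=\ker\Big(H^1(G_{S_K},\rho_K^*)\to\bigoplus_{v\in S_K}H^1(F_v,\rho_K^*)\Big).
\]
Since $\rho_K$ is totally even and non-trivial, the global Euler characteristic formula gives
\begin{equation} \label{eq_euler}
\dim H^1(G_\Sigma,\rho_K)=\dim H^2(G_\Sigma,\rho_K)\quad\text{for }\Sigma\supset S_K.
\end{equation}
For $v\in S_K$ we have $H^2(F_v,\rho_K)=0$, either by \eqref{eq_local} or because $\rho_K^*$ ramifies at $v$. Poitou--Tate duality now shows that $X_K$ and $Y_K$ have the same dimension, which we denote by $s(K)$.

\begin{prop} \label{prop_val}
For a finite set $Q$ of admissible primes, let $o_Q(K)=\ord_\lambda L_S(-1,\eta_Q\chi_K)$.
\begin{itemize}
\item[\normalfont(i)] We have $o_Q(K)\geq s(K)$ for all $Q$ and all $K\in\cK$.
\item[\normalfont(ii)] Let $K_0\in\cK$, and let $\cK_1\subset\cK\setminus\{K_0\}$ be finite. There is a set $Q$ of admissible primes, all split in $K_0$, such that $o_Q(K_0)=s(K_0)$, and $o_Q(K)\geq s(K)+s(K_0)$ for $K\in\cK_1$.
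\end{itemize}
\end{prop}

\begin{proof}
Let $\Sigma=S_K\cup Q$ and $T=R(2)\otimes\eta_Q\chi_K$. The character $\eta_Q\chi_K$ ramifies at every place of $\Sigma\setminus S$, so $o_Q(K)$ is the length of $H^2(G_\Sigma,T)$ by (MC). Since $G_\Sigma$ has $p$-cohomological dimension at most two,
\begin{equation} \label{eq_base_change}
H^2(G_\Sigma,T)/\lambda^j=H^2(G_\Sigma,T/\lambda^j).
\end{equation}
Taking $j=1$ and using \eqref{eq_euler}, we obtain
\[
o_Q(K)\geq\dim H^2(G_\Sigma,\rho_K)=\dim H^1(G_\Sigma,\rho_K)\geq s(K),
\]
which proves (i).

In order to prove (ii), put $s=s(K_0)$. Let $L$ be the compositum of the Hilbert class field of $F$, of $F(\zeta_p)$, of the field cut out by $\psi$, and of $K_0$ and the fields in $\cK_1$. Let $Z=\cO_S^\times/\cO_S^{\times p}\subset H^1(F,\mu_p)$. The extension $L/F$ is abelian, and a non-trivial character of an abelian group has no cohomology. Hence restriction to $G_L$ is injective on each of $X_{K_0}$, $Y_{K_0}$, $Z$, and the $Y_K$ with $K\in\cK_1$. Evaluation of cocycles gives a homomorphism to the sum of the dual spaces,
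\begin{equation} \label{eq_eval}
G_L\longrightarrow X_{K_0}^\vee\oplus Y_{K_0}^\vee\oplus Z^\vee\oplus\bigoplus_{K\in\cK_1}Y_K^\vee .
\end{equation}
Its image is stable under $\Gal(L/F)$, which acts on the summands through $\rho_{K_0}$, $\rho_{K_0}^*$, $\omega$, and the $\rho_K^*$.

No two of these characters are conjugate under $\Gal(\F/\F_p)$. Indeed, only $\omega$ is unramified outside $S$, and only $\rho_{K_0}$ is even. Furthermore, for distinct $K,K'\in\cK$, the character $\chi_K\chi_{K'}$ is trivial at $S$ and at infinity, so it ramifies outside $S$ by (A2).

The summands thus have no common constituent as semisimple $\F_p[\Gal(L/F)]$-modules, and the image of \eqref{eq_eval} is the direct sum of its projections. The first two projections span $X_{K_0}^\vee$ and $Y_{K_0}^\vee$ over $\F$. We can therefore choose $\sigma_1,\dots,\sigma_s\in G_L$ which map to a basis of each of these two spaces, and to zero in the other summands.

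By Chebotarev's theorem, there is a set $Q$ of $s$ primes whose Frobenius elements give these values in \eqref{eq_eval}. They split in $L$, and they are admissible because their components in $Z^\vee$ vanish. Localization at $Q$ is injective on $X_{K_0}$ and on $Y_{K_0}$, and is zero on $Y_K$ for $K\in\cK_1$.

For $K\in\cK_1\cup\{K_0\}$, each $H^2(F_\gq,\rho_K)$ with $\gq\in Q$ has dimension one. The Poitou--Tate sequence gives
\[
\dim H^2(G_\Sigma,\rho_K)=s+\dim\ker\Big(Y_K\to\bigoplus_{\gq\in Q}H^1(F_\gq,\rho_K^*)\Big).
\]
For $K\in\cK_1$ this equals $s+s(K)$, as required.

For $K=K_0$ it equals $s$, and so $H^1(G_\Sigma,\rho_K)=X_K$ by \eqref{eq_euler}. Write $\prod\nu_\gq=\zeta_p^{\,h}$ with $h\in H^1(G_\Sigma,\F_p)$. Since $\lambda^2\mid p$, the group $G_\Sigma$ acts on $T/\lambda^2$ through $\rho_K(1+\lambda h)$. The connecting map
\[
H^1(G_\Sigma,\rho_K)\longrightarrow H^2(G_\Sigma,\rho_K)
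\]
of $0\to\rho_K\to T/\lambda^2\to\rho_K\to0$ is thus the cup product with $h$.

A non-zero class in $X_K$ restricts to a non-zero unramified homomorphism at some $\gq\in Q$. Since $h$ ramifies at $\gq$ and $\mu_p\subset F_\gq$, their local cup product is non-zero. The connecting map is therefore injective, hence bijective. It follows that $H^2(G_\Sigma,T/\lambda^2)\simeq H^2(G_\Sigma,T/\lambda)$. By \eqref{eq_base_change} and Nakayama's lemma, $\lambda$ kills $H^2(G_\Sigma,T)$. Thus $o_Q(K_0)=s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_general}]
The assertion on $L$-values follows from \eqref{eq_acyclic}, (MC) and Nakayama's lemma. It thus suffices to find one $K$ which satisfies \eqref{eq_acyclic} and lies outside a given finite set of fields. Let $\psi$ be the Teichm\"uller lift of $\rho\omega^{-2}$.

By inflation and \eqref{eq_euler}, we may enlarge $S$ and extend $\delta$. We first arrange (A1) and (A2), taking $\delta_v$ to be a uniformizer at each new place. We then choose a prime $\gr\notin S$ which splits completely in $F(\zeta_p)$, in the field cut out by $\rho$, in the given fields, and in the finitely many quadratic extensions unramified outside $S$ and infinity. We add $\gr$ to $S$, with $\delta_\gr$ a non-square in $\cO_\gr^\times$. Condition \eqref{eq_local} still holds. Since $\gr$ is inert in every $K\in\cK$, the given fields are now excluded, and (A3) holds.

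It remains to prove that $s:=\min_{K\in\cK}s(K)$ is zero. Suppose that $s>0$. With $B$ as in Proposition \ref{prop_sturm}, consider the finite set
\[
\cK_B=\{F(\sqrt\xi):\xi\in\Xi,\ \tau(\xi)\leq B\}.
\]
Let $K_0$ be any field with $s(K_0)=s$. Take $Q$ from Proposition \ref{prop_val}(ii) with $\cK_1=\cK_B\setminus\{K_0\}$, and let $t$ generate $\prod_{\gq\in Q}\gq$. By Propositions \ref{prop_eis} and \ref{prop_val}, the series
\[
G=\lambda^{-s}\cE_Q=\sum c(\xi)q^\xi
\]
has integral coefficients, and the following hold.
\begin{itemize}
\item[(a)] $c(\xi_{K_0})\not\equiv0$.
\item[(b)] If $c(\xi)\not\equiv0$, then $\xi$ is a square in $F_\gq$ for all $\gq\in Q$, and $K=F(\sqrt\xi)$ satisfies $s(K)=s$ and $K\notin\cK_1$.
\item[(c)] $G|U_{t^2}\equiv G$.
\end{itemize}
For (c), we use \eqref{eq_projector} and $N\gq\equiv1\pmod p$.

By (b), the form $\Phi=G\theta_t$ satisfies the assumptions of Proposition \ref{prop_sturm}, and by (c),
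\[
\Phi|U_{t^2}=(G|U_{t^2})\,\theta_1\equiv G\theta_1\not\equiv0 .
\]
Hence the leading exponent $\xi$ of $G$ has $\tau(\xi)\leq B$. By (b), the field $F(\sqrt\xi)$ lies in $\cK_B\setminus\cK_1$, so $K_0\in\cK_B$. Since $K_0$ was arbitrary, every $K$ with $s(K)=s$ belongs to $\cK_B$. Using (b) once more, we find that
\begin{equation} \label{eq_one_class}
c(\xi)\not\equiv0\quad\text{implies}\quad F(\sqrt\xi)=K_0 .
\end{equation}

We now show that \eqref{eq_one_class} is impossible. By (A3), the field $K_0$ is not contained in the compositum of the Hilbert class field, $F(\zeta_p)$, and the field cut out by $\psi$. We can therefore choose a principal prime $l\cO\notin S\cup Q$ which splits in this compositum and is inert in $K_0$. We may also assume that $l$ divides no $\xi\in\Xi$ with $\tau(\xi)\leq B$.

By \eqref{eq_one_class}, every exponent of the reduction of $G$ has the form $l^{2j}\xi$, where $\xi\in\Xi$ is prime to $l$ and $F(\sqrt\xi)=K_0$. At $v=l\cO$ we have $x\equiv Nv\equiv1$ and $\chi_{K_0}(v)=-1$. Proposition \ref{prop_eis} thus gives
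\[
c(l^{2j}\xi)\equiv(2j+1)\,c(\xi).
\]
The coefficient of $q^{l^{2j}\xi}$ in $G'=G|U_{l^2}-3G$ is therefore congruent to $-4j\,c(\xi)$. It follows that $G'\not\equiv0$, and that its leading exponent is an element of $\Xi$ divisible by $l$. The value of $\tau$ at this exponent exceeds $B$.

On the other hand,
\[
\Phi'=G\theta_{tl}-3(G\theta_t)|V_{l^2}=(G-3G|V_{l^2})\,\theta_{tl}
\]
is a form of weight $3$ on $\Gamma(\gm,tl)$. It satisfies the assumptions of Proposition \ref{prop_sturm}, because the exponents of the reduction of $G$ have even valuation at every prime dividing $tl$. Since $\Phi'|U_{(tl)^2}\equiv G'\theta_1$, this contradicts Proposition \ref{prop_sturm}. Thus $s=0$.
\end{proof}

We make two observations before deriving the other theorems.

First, \eqref{eq_acyclic} also holds for a totally odd $\rho$ satisfying \eqref{eq_local}, for infinitely many totally imaginary $K$ with the prescribed completions at $S$. To see this, fix one such field $K_1$, apply Theorem \ref{thm_general} to $\rho\chi_{K_1}$, $S_{K_1}$ and $\delta=1$, and multiply the resulting characters by $\chi_{K_1}$.

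Second, let $\alpha$ and $\beta$ be characters of $G_\Sigma$ with $\alpha\beta=\omega$. If $H^i(G_\Sigma,\beta)=0$ for all $i$, then the Poitou--Tate sequence gives
\begin{equation} \label{eq_PT}
H^i(G_\Sigma,\alpha)\simeq\bigoplus_{v\in\Sigma}H^i(F_v,\alpha)\qquad(i=1,2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_ell}]
Let $\pi:E\to E'$ be the isogeny. Let $S$ consist of $p$ and the primes of bad reduction, and put $\Sigma=S_{\Q(\sqrt d)}$. There is an exact sequence
\[
0\longrightarrow\alpha_d\longrightarrow E^d[p]\longrightarrow\beta_d\longrightarrow0,
\]
where $\alpha_d$ and $\beta_d$ are the twists by $d$ of two fixed characters whose product is $\omega$. Exactly one of them is even, and the sign of $d$ determines which.

Each $\Q_v^\times$ has at least four square classes. For $v\in S$, we can thus choose $\delta_v$ so that $\alpha_d$ and $\beta_d$ are both non-trivial on $G_{\Q_v}$ when $d\in\delta_v\Q_v^{\times2}$. By Theorem \ref{thm_general}, there are infinitely many such $d$ of either sign for which the even character has no cohomology on $G_\Sigma$.

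For $v\in\Sigma\setminus\{p\}$, the local cohomology of both characters vanishes. At $p$, each has only an $H^1$, of dimension one. Thus $W=H^1(\Q_p,E^d[p])$ is a plane which contains the line $W_\alpha=H^1(\Q_p,\alpha_d)$, with quotient $H^1(\Q_p,\beta_d)$.

The group $H^1(G_\Sigma,E^d[p])$ is isomorphic to the $H^1$ of the odd character. By \eqref{eq_PT}, it maps isomorphically onto a line $I\subset W$, and $I=W_\alpha$ exactly when $\alpha_d$ is odd. Therefore
\[
\Sel_p(E^d)\simeq I\cap W_f,
\]
where $W_f\subset W$ is the line $E^d(\Q_p)/pE^d(\Q_p)$.

The Tate pairing on $W$ is symmetric and non-degenerate, so $W$ has at most two isotropic lines. The lines $W_\alpha$ and $W_f$ are isotropic, and so is $I$ by global reciprocity. The data $W$, $W_\alpha$, $W_f$ depend only on $\delta_p$, while the two signs of $d$ give different lines $I$. Hence $I=W_f$ for one sign, and $I\cap W_f=0$ for the other. This proves (i).

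In order to prove (ii), recall that $X_0(p)$ is a projective line over $\Q$ for these $p$, with rational cusps. By (i), we may assume that $r\geq1$. Choose distinct primes $v_1,\dots,v_r\not\equiv0,1\pmod p$. By weak approximation near a cusp, there is an isogeny $\pi:E\to E'$ over $\Q$ which, over each $\Q_{v_i}$, is a quadratic twist of the quotient of a Tate curve by $\mu_p$.

Let $0\leq j\leq r$. At $v_1,\dots,v_j$, let $\delta_v$ be the class which makes $E^d$ a Tate curve. At these primes $\beta_d=1\neq\omega$ locally. At the other primes of $S$, choose $\delta_v$ as before. Theorem \ref{thm_general} gives infinitely many $d$ for which $\beta_d$ is even and has no cohomology on $G_\Sigma$.

For these $d$ we have $H^1(G_\Sigma,E^d[p])=H^1(G_\Sigma,\alpha_d)$. A class in this group is a Selmer class exactly when it vanishes in $H^1(\Q_v,E^d)$ for all $v\in\Sigma$. By \eqref{eq_PT},
\begin{equation} \label{eq_sel}
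\Sel_p(E^d)\simeq\bigoplus_{v\in\Sigma}E'^d(\Q_v)/\pi E^d(\Q_v).
\end{equation}
The summand at each of $v_1,\dots,v_j$ is $\Q_v^\times/\Q_v^{\times p}$, of dimension one. The summand at $p$ has dimension $\epsilon\in\{0,1\}$, which depends only on $\delta_p$. The other summands vanish. Taking $j=r-\epsilon$ proves (ii).
\end{proof}

\begin{rem}
The proof of \eqref{eq_sel} works over any totally real $F$ if the character on $\ker\pi$ is totally even or totally odd. Suppose, for example, that $E/F$ has good reduction above $p$, and has a rational point of order $p$ which is non-zero in each of these reductions. Then the summands above $p$ consist of unramified classes of a non-trivial local character, so they vanish. Thus infinitely many twists of $E$ have trivial $p$-Selmer group. For such curves, this removes the witness and the hypotheses at the bad primes from the qualitative form of the results in \cite{BH,Ho}.
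\end{rem}

\begin{proof}[Proof of Theorem \ref{thm_app}]
For (i), let $S$ be the set of places above $p$. Choose $\delta_v$ so that $\omega^m\chi_{\delta_v}$ and $\omega^{m+1}\chi_{\delta_v}$ are both non-trivial. By the Quillen--Lichtenbaum isomorphism and the localization sequence (see \cite[Chapters V and VI]{We}),
\[
\mathsf K_{2m}(\cO_K)\otimes\Z_p\simeq H^2(\cO_K[1/p],\Z_p(m+1))
\]
is the direct sum of $\mathsf K_{2m}(\cO)\otimes\Z_p$ and a subgroup of $H^2(G_{S_K},\Z_p(m+1)\otimes\chi_K)$. It thus suffices to make $H^2(G_{S_K},\omega^{m+1}\chi_K)$ vanish.

For the signature of $K$ which makes $\omega^{m+1}\chi_K$ totally even, this is Theorem \ref{thm_general} for $\rho=\omega^{m+1}$. For the other signature, we apply the theorem to $\rho=\omega^{-m}$ and use \eqref{eq_PT}. The local terms vanish because $\omega^m\chi_K$ is non-trivial at every $v\in S_K$.

For (ii), suppose that $F_j$ has been constructed. Apply Theorem \ref{thm_general} over $F_j$ to $\rho=\omega\alpha^{-1}$, choosing $\delta$ so that $\alpha\chi_{\delta_v}\neq1$ for all $v\in S$. Let $F_{j+1}=K$ be the resulting field. Since $p$ is odd,
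\[
H^1_{\mathrm{ur}}(F_{j+1},\alpha)=H^1_{\mathrm{ur}}(F_j,\alpha)\oplus H^1_{\mathrm{ur}}(F_j,\alpha\chi_K).
\]
The character $\alpha\chi_K$ is non-trivial at every $v\in S_K$, so its unramified classes are locally trivial there. The last summand therefore vanishes by \eqref{eq_PT}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} O. Beckwith, \emph{Indivisibility of class numbers of imaginary quadratic fields}, Res. Math. Sci. 4 (2017).

\bibitem{BH} O. Beckwith and T. Ho\`ang, \emph{Selmer groups of CM-twists of elliptic curves}, arXiv:2609.23847.

\bibitem{BKLS} M. Bhargava, Z. Klagsbrun, R. J. Lemke Oliver and A. Shnidman, \emph{$3$-isogeny Selmer groups and ranks of abelian varieties in quadratic twist families over a number field}, Duke Math. J. 168 (2019).

\bibitem{Br} J. H. Bruinier, \emph{Nonvanishing modulo $\ell$ of Fourier coefficients of half-integral weight modular forms}, Duke Math. J. 98 (1999).

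\bibitem{DR} P. Deligne and K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).

\bibitem{Fi} T. Fisher, \emph{Some examples of $5$ and $7$ descent for elliptic curves over $\Q$}, J. Eur. Math. Soc. 3 (2001).

\bibitem{Fr} G. Frey, \emph{On the Selmer group of twists of elliptic curves with $\Q$-rational torsion points}, Canad. J. Math. 40 (1988).

\bibitem{Ho} T. Ho\`ang, \emph{Relative class numbers of CM extensions: valuation bounds and indivisibility}, arXiv:2611.36495.

\bibitem{JO} K. James and K. Ono, \emph{Selmer groups of quadratic twists of elliptic curves}, Math. Ann. 314 (1999).

\bibitem{JN} H. Johnston and A. Nickel, \emph{An unconditional proof of the abelian equivariant Iwasawa main conjecture and applications}, arXiv:2010.03186.

\bibitem{KO} W. Kohnen and K. Ono, \emph{Indivisibility of class numbers of imaginary quadratic fields and orders of Tate--Shafarevich groups of elliptic curves with complex multiplication}, Invent. Math. 135 (1999).

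\bibitem{Ko} V. A. Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift, Vol. II, Birkh\"auser, 1990.

\bibitem{Mat} K. Matsuno, \emph{Construction of elliptic curves with large Iwasawa $\lambda$-invariants and large Tate--Shafarevich groups}, Manuscripta Math. 122 (2007).

\bibitem{Ma77} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).

\bibitem{Ma79} B. Mazur, \emph{On the arithmetic of special values of $L$ functions}, Invent. Math. 55 (1979).

\bibitem{Ok} A. Okounkov, \emph{Brunn--Minkowski inequality for multiplicities}, Invent. Math. 125 (1996).

\bibitem{OS} K. Ono and C. Skinner, \emph{Fourier coefficients of half-integral weight modular forms modulo $\ell$}, Ann. of Math. 147 (1998).

\bibitem{Pr} K. Prasanna, \emph{On $p$-adic properties of central $L$-values of quadratic twists of an elliptic curve}, Canad. J. Math. 62 (2010).

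\bibitem{Sh} G. Shimura, \emph{On Eisenstein series of half-integral weight}, Duke Math. J. 52 (1985).

\bibitem{SW} C. Skinner and A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).

\bibitem{St} J. Sturm, \emph{On the congruence of modular forms}, Lecture Notes in Math. 1240, Springer, 1987.

\bibitem{Wa} L. Washington, \emph{The non-$p$-part of the class number in a cyclotomic $\Z_p$-extension}, Invent. Math. 49 (1978).

\bibitem{We} C. Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145, Amer. Math. Soc., 2013.

\bibitem{Wi90} A. Wiles, \emph{The Iwasawa conjecture for totally real fields}, Ann. of Math. 131 (1990).

\bibitem{Wi15} A. Wiles, \emph{On class groups of imaginary quadratic fields}, J. Lond. Math. Soc. 92 (2015).

\end{thebibliography}

\end{document}
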